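\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{QU}[lem]{Question}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\def\bP{\mathbb{P}}\def\bC{\mathbb{C}}\def\bZ{\mathbb{Z}}\def\bG{\mathbb{G}}
\def\cO{\mathcal{O}}\def\cD{\mathcal{D}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}\def\cT{\mathcal{T}}\def\cW{\mathcal{W}}\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\stabirr}{stab.irr}
\DeclareMathOperator{\Pic}{Pic}
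\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}

\title{On the stable degree of irrationality of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the degree of irrationality is not a stable birational invariant of complex surfaces: there are surfaces of general type with $\irr(S\times\bP^1)<\irr(S)$, and the ratio between $\irr(S)$ and $\stabirr(S)=\min_k\irr(S\times\bP^k)$ can be arbitrarily large. We also show that $\stabirr(S)=O(g^{1/3})$ for $K3$ surfaces of genus $g$ and Picard rank one, so that the square root growth conjectured by Stapleton fails after stabilization. The maps of low degree come from degeneracy loci of morphisms of vector bundles, while the lower bounds rest on the Cayley--Bacharach condition and on a classification of invariant subvarieties in a space of matrices.
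\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n$, and let $\irr(X)$ be its \emph{degree of irrationality}, namely the least $d$ for which there is a generically finite map $X\dashrightarrow\bP^n$ of degree $d$. Just as this number quantifies the failure of rationality, the \emph{stable degree of irrationality}
\[
\stabirr(X):=\min\{\irr(X\times\bP^k)\;|\;k\geq0\}
\]
quantifies the failure of stable rationality. We refer to \cite{BDELU,Bas17,CM} for these and other measures of irrationality.

One always has $\stabirr(X)\leq\irr(X)$, and a basic problem, taken up by Bastianelli in \cite{Bas17}, is to understand when the inequality is strict. For curves it never is: both numbers equal the gonality. For threefolds it can be, since there exist stably rational threefolds which are not rational (\cite{BCSS}). The case of surfaces has, to our knowledge, remained open, with all the available results giving equality. A stably rational surface is rational by Castelnuovo's criterion, and $\stabirr(S)=\irr(S)$ holds for ruled surfaces and for every smooth surface of degree $\geq5$ in $\bP^3$ (\cite{Bas17}; see \cite{Yang} for very general hypersurfaces of large degree in any dimension).

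In this paper we settle the case of surfaces. A single factor $\bP^1$ may already lower the degree of irrationality, and the drop gets larger as more factors are allowed:

\begin{thmIntr}\label{thmA}
For every integer $k\geq1$ and every real number $\lambda<\frac{k+3}{2}$, there exists a smooth projective surface $S$ with ample canonical bundle such that
\[
\irr(S)\geq\lambda\cdot\irr(S\times\bP^k).
\]
\end{thmIntr}

\begin{corIntr}
The ratio $\irr(S)/\stabirr(S)$ is unbounded among smooth projective surfaces.
\end{corIntr}

Our second result concerns polarized $K3$ surfaces $(S,L)$ of genus $g$. Stapleton proved that $\irr(S)=O(\sqrt g)$, and conjectured that $\sqrt g$ is the exact order of growth when $S$ is very general (\cite{Sta}, see also \cite[Section~1.2]{CM}). His bound was later sharpened by a constant factor, and in low genus (\cite{Mor,MR}); we are not aware of any better estimate for $\stabirr(S)$. It turns out that the stable invariant grows with a smaller exponent:

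\begin{thmIntr}\label{thmC}
Let $(S,L)$ be a polarized $K3$ surface of genus $g$ with $\Pic(S)=\bZ\cdot L$.
\begin{enumerate}[{\rm (1)}]
\item The inequality $\stabirr(S)<(36g)^{1/3}+23$ holds.
\item If $g=r(r+1)(d-1)$ for integers $d>r\geq1$, then $\irr(S\times\bP^{r-1})\leq d$. In particular, $\stabirr(S)\leq d$ if $g=d(d-1)^2$.
\end{enumerate}
\end{thmIntr}

Hence the stable form of Stapleton's conjecture is false, and the conjecture itself cannot be proved by any obstruction which is a stable birational invariant. For comparison, \cite{Mor} gives $\irr(S)\leq d$ in genus $2+2(d-1)(d-2)$, that is $g=6,14,26$ for $d=3,4,5$; the corresponding genera in Theorem~\ref{thmC} are $12,36,80$.

We now outline the proofs. Moretti observed in \cite{Mor} that three sections of a rank $2$ bundle define a map $S\dashrightarrow\bP^2$ whose fibers lie in zero loci of sections. We consider instead bundles $A,B$ of ranks $r,r+1$ and a space $V\subset\Hom(A,B)$ of dimension $r+2$. A general vector of $A$ should be annihilated by a single element of $\bP(V)$, which gives a map
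\[
\bP(A)\dashrightarrow\bP(V)=\bP^{r+1}
\]
of degree at most $c_2(B-A)$. On a $K3$ surface we take $A$ and $B$ stable with $c_1=-L$. The degree is then close to $g/r^2$, and there are enough morphisms as long as $r$ stays below a constant times $g^{1/3}$.

For Theorem~\ref{thmA} one also needs a lower bound for $\irr(S)$, and it has to be one which does not survive stabilization. The source of this bound is the following: the elements of $\bP(V)$ that degenerate at a given point of $S$ form a cycle of codimension $2$ and degree $\binom{r+1}{2}$. So if $r\geq2$, no surface in $\bP(V)$ parametrizes degeneracy loci which sweep out $S$ exactly once. Our task is to produce a surface on which these degeneracy loci are the only candidates for fibers of low degree, and we do it in two steps.

First, we construct a variety $Y$ of large dimension in which every subvariety of codimension $2$ and low degree is a degeneracy locus. It is a flat projective bundle over a curve, with fiber a space of matrices of linear forms; the key point is a classification of invariant subvarieties of this fiber (Proposition~\ref{classification}). Second, we take for $S$ a complete intersection in $Y$ of very unbalanced multidegree, and show that the fibers of a map $S\dashrightarrow\bP^2$ of low degree extend to subvarieties of codimension $2$ in $Y$. This step generalizes an argument of Levinson, Stapleton and Ullery \cite{LSU} for divisors of large degree.

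\vspace{3mm}

\textbf{Structure of the paper.} Section~\ref{sec:prelim} contains the construction of maps from degeneracy loci, the extension result for families of subvarieties, and the facts on $K3$ surfaces that we use. Theorem~\ref{thmA} is proved in sections~\ref{sec:inv} and~\ref{sec:gentype}, and Theorem~\ref{thmC} in section~\ref{sec:K3}, which is independent of the previous two. Some open questions are collected in section~\ref{sec:questions}.

\section{Preliminaries}\label{sec:prelim}

All varieties are defined over $\bC$, and projective bundles parametrize lines. The fiber of a vector bundle $A$ at a point $x$ is denoted by $A(x)$.

\subsection{Maps from degeneracy loci}
Let $\varphi:A\to B$ be a morphism between vector bundles of ranks $r\geq1$ and $r+1$ on a smooth variety. We write $D(\varphi)$ for the subscheme defined by the $r\times r$ minors of $\varphi$. All its components have codimension $\leq2$. If they have codimension $2$, then $D(\varphi)$ is Cohen--Macaulay and its class is $c_2(B-A)$, the degree $2$ part of $c(B)/c(A)$ (\cite[Theorem~14.4]{Ful}).

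For $r=1$, the following is the construction of \cite[Section~1]{Mor}.

\begin{lem}\label{construction}
Let $A,B$ be vector bundles of ranks $r,r+1$ on a smooth projective surface $S$, and let $V\subset\Hom(A,B)$ be a subspace such that $D(\psi)$ is finite for every nonzero $\psi\in V$. Assume that there exist $x\in S$ and nonzero elements $w\in A(x)$, $\varphi\in V$ such that:
\begin{enumerate}[{\rm (1)}]
\item $\ker\varphi(x)=\bC\cdot w$.
\item The map $\mathrm{ev}_w:V\to B(x)$, $\psi\mapsto\psi(w)$ is surjective.
\end{enumerate}
Then $\irr(S\times\bP^{r-1})\leq c_2(B-A)$.
\end{lem}
\begin{proof}
After replacing $V$ by the span of $\varphi$ and $r+1$ elements mapping to a basis of $B(x)$, we have $\dim V=r+2$. Consider the set $\Omega\subset\bP(A)$ of points $(x',[w'])$ such that $\mathrm{ev}_{w'}$ is surjective and a generator of its kernel has rank $r-1$ at $x'$. It is open and contains $(x,[w])$. The rule $(x',[w'])\mapsto\ker(\mathrm{ev}_{w'})$ defines a morphism $\Omega\to\bP(V)$, whose fiber over $[\psi]$ injects into $D(\psi)$. Both varieties have dimension $r+1$, so this morphism is dominant of degree $\leq c_2(B-A)$. Finally, $\bP(A)$ is birational to $S\times\bP^{r-1}$.
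\end{proof}

\subsection{The Cayley--Bacharach condition}
A finite set $\Gamma\subset\bP^M$ satisfies $\mathrm{CB}(m)$ if no form of degree $\leq m$ vanishes at all points of $\Gamma$ except exactly one. The next lemma is a variant of a theorem of Banerjee (\cite[Theorem~1.13]{Ban}, see also \cite[Sections~2--3]{LSU}); we give a proof of the form that we need.

Recall that a reduced curve of degree $e$ is cut out set-theoretically by cones of degree $e$, and has at most $e^2$ singular points. If it is irreducible, its arithmetic genus satisfies $2p_a-2<e^2$.

\begin{lem}\label{CB}
Given $M\geq2$ and $C\geq1$, there is an integer $c$ with the following property. For $m\gg0$, every nonempty set $\Gamma\subset\bP^M$ satisfying $\mathrm{CB}(m)$ and $|\Gamma|\leq Cm$ lies on a reduced curve $D_\Gamma$ such that:
\begin{enumerate}[{\rm (1)}]
\item $\deg D_\Gamma\leq c$ and $|\Gamma|\geq(m-c)\deg D_\Gamma$.
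\item The components of $D_\Gamma$ are exactly the irreducible curves of degree $\leq c$ which contain at least $m/2$ points of $\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
Set $t=\lceil8C\rceil$ and $E=t^{M+1}$. Call an irreducible curve \emph{heavy} if it has degree $\leq E$ and contains at least $m/(4E)$ points of $\Gamma$. By B\'ezout, $l$ distinct heavy curves contain at least $lm/(4E)-l^2E^2$ points of $\Gamma$. Thus for $m\gg0$ there are at most $4CE$ heavy curves, and their union $D$ has degree at most $e:=\lceil4CE^2\rceil$.

We first note that a subset $\Gamma'\subset\Gamma\setminus D$ with more than $m/4$ points imposes at least $\binom{t+2}{2}$ conditions on forms of degree $t$. Indeed, the common zero locus of the forms of degree $t$ through $\Gamma'$ imposes as many conditions as $\Gamma'$. If this number is less than $\binom{t+2}{2}$, the locus has dimension $\leq1$. It can be cut out by $M+1$ of these forms, so the degrees of its components add up to at most $E$ (\cite[Example~12.3.1]{Ful}). Each component contains at most $m/(4E)$ points of $\Gamma'$, hence $|\Gamma'|\leq m/4$.

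Now suppose that there is a point $p\in\Gamma\setminus D$. In any subset of $\Gamma\setminus(D\cup\{p\})$ with more than $m/4$ points, we can find $\binom{t+2}{2}-1=t(t+3)/2$ points which, together with $p$, impose independent conditions in degree $t$. Some form of degree $t$ vanishes at these points and not at $p$. We remove them and repeat until at most $m/4$ points are left; the forms used have total degree at most $2Cm/(t+3)\leq m/4$. Multiply them by a linear form through each remaining point and by a cone through $D$, none vanishing at $p$. The product has degree $\leq m/2+e$, which contradicts $\mathrm{CB}(m)$. Therefore $\Gamma\subset D$.

Let $D_i$ be a component of $D$, of degree $e_i$, and let $\Gamma_i$ be the (nonempty) set of points of $\Gamma\cap D_i$ at which $D$ is smooth. Put $m_1=m-e-e^2$ and assume that $|\Gamma_i|\leq e_i(m_1-e_i)$. Then $H^1(\cO_{D_i}(m_1)(-\Gamma_i))=0$ for degree reasons. As forms of degree $m_1\geq e_i$ cut out a complete linear series on $D_i$ (\cite{GLP}), one of them vanishes at all points of $\Gamma_i$ except exactly one point $p$. Multiplying by a cone through the other components and by linear forms through the singular points of $D$, all nonzero at $p$, we contradict $\mathrm{CB}(m)$ again.

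So $|\Gamma_i|\geq e_i(m-c)$ with $c=2e+e^2$. This gives (1) for $D_\Gamma=D$, and shows that every $D_i$ contains at least $m/2$ points of $\Gamma$. Any other irreducible curve of degree $\leq c$ meets $D$ in at most $c^2$ points, which gives (2).
\end{proof}

\subsection{Extending families of subvarieties}
Let $X\subset\bP^M$ be a smooth projective variety of dimension $\geq2$. A \emph{plane family} on $X$ is an irreducible closed subvariety $\cZ\subset X\times\bP^2$, with $\dim\cZ=\dim X$, which dominates both factors. Its fiber $Z_b$ over a general point $b\in\bP^2$ is reduced of pure codimension $2$ in $X$, and we set $\deg\cZ:=\deg Z_b$. For instance, the graph of a map $X\dashrightarrow\bP^2$ of degree $d$ on a surface is a plane family of degree $d$.

\begin{prop}\label{extension}
Let $Y\subset\bP^M$ be a smooth projective variety of dimension $\geq3$, and let $C\geq1$, $\eta>0$. For $m\gg0$, the following holds for every smooth divisor $X\in|\cO_Y(m)|$: any plane family $\cZ$ on $X$ with $\deg\cZ\leq Cm$ is contained in a plane family $\cG$ on $Y$ such that
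\[
m\cdot\deg\cG\leq(1+\eta)\deg\cZ.
\]
\end{prop}

When $X$ is a surface, this is essentially contained in \cite[Section~3]{LSU}. In general we apply that argument to linear sections and then lift the resulting curves, using the infinitesimal approach to lifting problems of Chiantini and Ciliberto \cite{CC}.

\begin{proof}
Let $H$ be the hyperplane class, and fix $c_0\geq0$ such that $K_Y+c_0H$ is globally generated. Write $\dim X=k+2$, and let $\bG$ be the Grassmannian of linear subspaces of codimension $k$ in $\bP^M$ (a point if $k=0$).

For general $\Lambda\in\bG$ the surface $X\cap\Lambda$ is smooth, and $\cZ\cap(\Lambda\times\bP^2)$ is a reduced surface all of whose components dominate $X\cap\Lambda$. Its fiber $\Gamma=Z_b\cap\Lambda$ over a general $b$ consists of $\deg\cZ$ points, at which both projections are \'etale. The trace on $\bP^2$ of the pullback of a holomorphic $2$-form on $X\cap\Lambda$ is zero. Hence no such form vanishes at all points of $\Gamma$ except exactly one (cf.~\cite[Proposition~4.2]{Bas12}). Since $K_{X\cap\Lambda}=K_Y+(m+k)H$, the set $\Gamma$ satisfies $\mathrm{CB}(m')$ with $m'=m-c_0$, and $|\Gamma|\leq2Cm'$ for $m\gg0$.

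Lemma~\ref{CB} provides a constant $c$, independent of $m$, and a curve $D_{b,\Lambda}:=D_\Gamma$. This curve lies in $Y\cap\Lambda$ by B\'ezout, because $Y\cap\Lambda$ is cut out by forms of degree $\leq\deg Y$. By the intrinsic description in Lemma~\ref{CB}.(2), the curves $D_{b,\Lambda}$ form an algebraic family over a dense open subset of $\bP^2\times\bG$. The incidence variety $\{(p,b,\Lambda)\,|\,p\in Z_b\cap\Lambda\}$ is irreducible, so it lies in a component
\[
\cD\subset Y\times\bP^2\times\bG
\]
of the closure of this family, with $\dim\cD=\dim\bG+3$. We define $\cG$ as the image of $\cD$ in $Y\times\bP^2$; it is irreducible and contains $\cZ$.

We claim that its general fiber $G_b$ has dimension $\leq k+1$. Fix $b$ general, then $\Lambda$ general, and let $\nu:\tilde D\to\bP^M$ be the normalization of a component of $D_{b,\Lambda}$. Moving $\Lambda$ deforms $\nu$, and gives a characteristic map
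\[
\sigma:T_\Lambda\bG\otimes\cO_{\tilde D}\longrightarrow\cN:=\left(\nu^*T_{\bP^M}/T_{\tilde D}\right)/\text{torsion}.
\]
The deformations of this component sweep out a variety of dimension $1+\rk\sigma$, so we must prove $\rk\sigma\leq k$. The component contains at least $m'/2-c^2$ points $p\in\Gamma$ at which $D_{b,\Lambda}$ is smooth. At such a point $Z_b$ is smooth and transverse to $\Lambda$. When $\Lambda$ moves, $p$ moves inside $Z_b$ and stays on the curve. Thus the image of $\sigma(p)$ lies in the image of $T_pZ_b$, which has dimension $\leq k$.

If $\rk\sigma>k$, choose $k+1$ generically independent sections in the image of $T_\Lambda\bG$, and let $\cN'\subset\cN$ be the saturation of the subsheaf that they generate. Their wedge product vanishes at all the points $p$, so $\deg\cN'\geq m'/2-c^2$. On the other hand $\cN/\cN'$ is globally generated, and therefore
\[
\deg\cN'\leq\deg\cN\leq(M+1)c+c^2.
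\]
This is impossible for $m\gg0$, and the claim follows.

The variety $\{(p,b,\Lambda)\,|\,p\in G_b\cap\Lambda\}$ is irreducible and contains $\cD$. By the claim its dimension $\dim\cG+\dim\bG-k$ is at most $\dim\cD$, so it equals $\cD$. We deduce that $\dim\cG=k+3=\dim Y$, and that $G_b\cap\Lambda\subset D_{b,\Lambda}$ for general $(b,\Lambda)$. Lemma~\ref{CB}.(1) now gives $\deg\cZ\geq(m'-c)\deg G_b$, which implies the required inequality for $m\gg0$.

It remains to see that $\cG$ dominates $Y$. Otherwise its image is $X$, which is then covered by irreducible curves of degree $\leq c$. The general member $D$ of a covering family has generically globally generated normal sheaf, so $K_X\cdot D\leq2g(\tilde D)-2<c^2$. But $K_X\cdot D\geq m'$, a contradiction.
\end{proof}

\subsection{Sheaves and zero-cycles on $K3$ surfaces}\label{K3prelim}
Let $(S,L)$ be a polarized $K3$ surface with $\Pic(S)=\bZ\cdot L$ and $L^2=2g-2$. By stability we mean slope stability, a sheaf of rank $\rho>0$ with $c_1=cL$ having slope $c/\rho$. The Mukai vector $v(E)=(\rk E,c_1(E),\rk E+\mathrm{ch}_2(E))$ satisfies $\chi(E,F)=-\langle v(E),v(F)\rangle$, where
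\[
\langle(\rho,cL,s),(\rho',c'L,s')\rangle=cc'L^2-\rho s'-\rho's.
\]
We will use the following known results.

\begin{enumerate}[(F1)]
\item Every stable sheaf $E$ satisfies $v(E)^2\geq-2$. Conversely, any $v=(\rho,-L,s)$ with $\rho>0$ and $v^2\geq-2$ is the Mukai vector of a stable sheaf (\cite[Chapters~9--10]{Huy}; for such $v$ semistability and stability agree).

\item (Mumford \cite{Mum}) Let $n_1,\dots,n_l>0$. A subvariety of $S^l$ along which the cycles $\sum n_ix_i$ are rationally equivalent is isotropic for the symplectic form $\sum n_i\,\mathrm{pr}_i^*\omega_S$. In particular, it has dimension $\leq l$.

\item The variety $H_n$ of subschemes of length $n$ supported at a fixed point of $S$ is irreducible of dimension $n-1$, and its general element is curvilinear (\cite{Bri}). The variety $H_{n-1,n}$ of nested pairs $\xi'\subset\xi$ in $H_{n-1}\times H_n$ is irreducible as well (see \cite{BE}).
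\end{enumerate}

\begin{lem}\label{socle}
For $c\geq2$, the locus of $\xi\in H_n$ such that $\cO_\xi$ has a socle of dimension $c$ is empty or has dimension $\leq n-1-c$.
\end{lem}
\begin{proof}
The fiber of $H_{n-1,n}\to H_n$ over $\xi$ is the projectivization of the socle, which is a point if $\xi$ is curvilinear. By (F3), the preimage of our locus has dimension $\leq n-2$, and its fibers have dimension $c-1$.
\end{proof}

\section{Invariant subvarieties}\label{sec:inv}

In this section and the next one, we fix $r\geq2$ and a vector space $U$ of dimension $r+2$. We write
\[
N=\binom{r+1}{2},\qquad\kappa=\frac{r+2}{2},\qquad W=\Hom(U\otimes\bC^r,\bC^{r+1}).
\]
The group $\GL_r\times\GL_{r+1}$ acts on $\bP(W)$. Each $u\in\bP(U)$ defines an invariant subvariety
\[
\Delta_u:=\{[\tau]\in\bP(W)\;|\;\tau(u\otimes-):\bC^r\to\bC^{r+1}\text{ is not injective}\},
\]
which is a cone over a generic determinantal variety. It is irreducible of codimension $2$ and degree $N$, and it determines $u$. Our aim is to prove:

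\begin{prop}\label{classification}
Let $F\subset\bP(W)$ be an irreducible subvariety of codimension $2$, invariant under $\GL_r\times\GL_{r+1}$. Then either $F=\Delta_u$ for some $u\in\bP(U)$, or $\deg F\geq\kappa N$.
\end{prop}

We regard an element of $W$ as a list of $r+1$ rows in $R:=(U\otimes\bC^r)^\vee$, and denote by $\hat F\subset R^{r+1}$ the affine cone over $F$. The locus where the rows are linearly dependent has codimension $r(r+1)>2$, so it does not contain $\hat F$. The two alternatives in the statement will be distinguished by the projection $\hat F\to R^r$ which forgets the last row; thus Proposition~\ref{classification} follows from the next two lemmas.

\subsection{The multidegree}
\begin{lem}
If $\hat F\to R^r$ is dominant, then $\deg F\geq\kappa N$.
\end{lem}
\begin{proof}
The diagonal torus of $\GL_r\times\GL_{r+1}$ acts on $W$ with weights $y_j-x_i$, where $1\leq i\leq r$ and $1\leq j\leq r+1$. The multidegree of $\hat F$ (i.e. its equivariant class, see \cite[Chapter~8]{MS}) is a quadratic form in these weights with integer coefficients, symmetric in the $x_i$ and in the $y_j$. So it can be written as
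\[
Q(x)-\gamma\Big(\sum_ix_i\Big)\Big(\sum_jy_j\Big)+\beta\sum_jy_j^2+\beta'\sum_{j<j'}y_jy_{j'}
\]
with $\beta,\beta',\gamma\in\bZ$, and it is unchanged when the same constant is added to all the variables. Differentiating with respect to this constant and taking the coefficient of $y_1$, we find
\begin{equation}\label{shift}
2\beta=r(\gamma-\beta').
\end{equation}
The degree is the value at $x_i=0$, $y_j=1$, namely $\deg F=(r+1)\beta+N\beta'=\gamma N$.

Setting only $x_i=0$, we see that the irreducible subvariety $F'\subset\bP(R)^{r+1}$ defined by $\hat F$ has class $\beta\sum h_j^2+\beta'\sum_{j<j'}h_jh_{j'}$, where the $h_j$ are the hyperplane classes. Let $p=\dim\bP(R)$ and $\Omega=h_1^{p-2}h_2^{p-2}\prod_{j\geq3}h_j^p$. Then
\[
F'\cdot\Omega\cdot h_1^2=F'\cdot\Omega\cdot h_2^2=\beta,\qquad F'\cdot\Omega\cdot h_1h_2=\beta',
\]
and the Khovanskii--Teissier inequality (\cite[Section~1.6]{Laz}) gives $\beta'\geq\beta\geq0$.

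By assumption $F'\to\bP(R)^r$ is surjective, and $\beta$ is the degree of its general fiber. Hence $\beta>0$, and \eqref{shift} forces $\gamma-\beta'\geq1$ and $\beta\geq r/2$. We conclude that $\gamma\geq\beta'+1\geq\beta+1\geq\kappa$.
\end{proof}

\subsection{The conormal space}
In the remaining case we study conormal vectors in a Grassmannian, in the spirit of Cayley's characterization of Chow forms (cf.~\cite{GM}).

\begin{lem}
If $\hat F\to R^r$ is not dominant, then $F=\Delta_u$ for some $u\in\bP(U)$.
\end{lem}
\begin{proof}
By invariance under $\GL_{r+1}$, the row spaces of the elements of maximal rank in $\hat F$ form an irreducible closed subvariety $\cF\subset\Gr(r+1,R)$ of codimension $2$. The hypothesis says that the irreducible variety
\[
\cF':=\{\Lambda'\in\Gr(r,R)\;|\;\Lambda'\subset\Lambda\text{ for some }\Lambda\in\cF\}
\]
is not the whole $\Gr(r,R)$. Let $\Lambda\in\cF$ be general, and let $P\subset\Hom(\Lambda,R/\Lambda)^\vee=\Lambda\otimes\Lambda^\perp$ be the ($2$-dimensional) conormal space of $\cF$ at $\Lambda$.

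Let us first determine $P$. Take a general hyperplane $\Lambda'\subset\Lambda$, and a nonzero conormal vector $\nu\in\Lambda'\otimes\Lambda'^\perp$ of $\cF'$ at $\Lambda'$. It annihilates the first order deformations of $\Lambda'$ inside $\Lambda$, hence $\nu\in\Lambda'\otimes\Lambda^\perp$. Every tangent vector to $\cF$ at $\Lambda$ lifts to a deformation of the flag $\Lambda'\subset\Lambda$, hence $\nu\in P$. Therefore
\[
P\cap(\Lambda'\otimes\Lambda^\perp)\neq0\quad\text{for a general hyperplane }\Lambda'\subset\Lambda.
\]
Given a tensor $\nu\in P$, the hyperplanes $\Lambda'$ with $\nu\in\Lambda'\otimes\Lambda^\perp$ form a linear subspace of codimension $\rk\nu$ in $\bP(\Lambda^\vee)$. As $[\nu]$ moves in the line $\bP(P)$, these subspaces cover a dense subset. It follows that the general element of $P$ has rank one, and that its factor in $\Lambda$ is not constant. Such a pencil has the form
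\[
P=\Lambda_0\otimes z,
\]
where $\Lambda_0\subset\Lambda$ has dimension $2$ and $0\neq z\in\Lambda^\perp\subset U\otimes\bC^r$.

We have obtained a $\GL_r$-equivariant rational map $\cF\dashrightarrow\bP(U\otimes\bC^r)$, $\Lambda\mapsto[z]$. Let $\Xi$ be the closure of its image and $s=\dim\Xi$; we restrict to a dense open subset of $\cF$ on which the map is a smooth morphism to the smooth locus of $\Xi$. Consider a tangent vector $\theta\in T_\Lambda\cF\subset\Hom(\Lambda,R/\Lambda)$, with corresponding variation $\dot z$ of $z$. Differentiating the relation $z|_\Lambda=0$ gives
\[
\dot z(v)+z(\theta(v))=0\quad\text{for all }v\in\Lambda.
\]
For $v\in\Lambda_0$ the second term vanishes, because $v\otimes z$ is conormal. So $\Lambda_0$ is contained in the annihilator $K_z\subset R$ of the affine tangent space of $\Xi$ at $[z]$. Note that $K_z$ has codimension $s$ in the hyperplane $z^\perp\subset R$.

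Now we count dimensions. Since $\Gr(r+1,z^\perp)$ has codimension $r+1$ in $\Gr(r+1,R)$, the fiber over a general $[z]\in\Xi$ has codimension $t:=s-r+1$ in $\Gr(r+1,z^\perp)$; in particular $t\geq0$. We have just seen that this fiber lies in the Schubert variety $\{\Lambda\,|\,\dim(\Lambda\cap K_z)\geq2\}$, which has codimension $2t$. Hence $t=0$, that is, $\dim\Xi=r-1$.

Finally, the closure of any $\GL_r$-orbit in $\bP(U\otimes\bC^r)$ contains a decomposable tensor, so $\Xi$ contains $\bP(u\otimes\bC^r)$ for some $u$. By dimension the two coincide. Thus a general element of $\hat F$ vanishes on a nonzero vector of $u\otimes\bC^r$, which means that $F=\Delta_u$.
\end{proof}

\section{Surfaces of general type}\label{sec:gentype}

This section is devoted to the proof of Theorem~\ref{thmA}. We keep the notation of section~\ref{sec:inv} with $r=k+1$, so that $\lambda<\kappa$.

\subsection{The ambient variety}
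The following construction is modelled on Mumford's example of a nef divisor which is not ample (\cite[Example~1.5.2]{Laz}).

The compact group $\mathrm U(r)\times\mathrm U(r+1)$ has a finitely generated dense subgroup, and the fundamental group of a curve of genus $h$ surjects onto the free group on $h$ generators. So we can fix a smooth projective curve $T$ and a representation $\pi_1(T)\to\mathrm U(r)\times\mathrm U(r+1)$ with dense image. Let $A_0,B_0$ be the corresponding flat bundles of ranks $r,r+1$, and consider
\[
\pi:Y=\bP\left(U^\vee\otimes A_0^\vee\otimes B_0\right)\longrightarrow T.
\]
This is a smooth projective variety of dimension $n:=\dim W$. It is the quotient of $\tilde T\times\bP(W)$ by $\pi_1(T)$, where $\tilde T$ is the universal cover.

Set $A=\pi^*A_0\otimes\cO_Y(-1)$ and $B=\pi^*B_0$, where $\cO_Y(-1)$ is the tautological subbundle. Each $u\in U$ gives a morphism $\varphi_u:A\to B$, linear in $u$. For $u\neq0$ the scheme $\Phi_u:=D(\varphi_u)$ is reduced and irreducible of codimension $2$, since it pulls back to $\tilde T\times\Delta_u$.

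\begin{prop}\label{ambient}
There is an embedding $Y\subset\bP^M$ with the following property. If $\delta$ denotes the common degree of the varieties $\Phi_u$, then every other irreducible subvariety of codimension $2$ in $Y$ has degree $\geq\kappa\delta$.
\end{prop}
\begin{proof}
Let $\zeta$ be the dual of the tautological class, and $f$ the class of a fiber of $\pi$. The monodromy is unitary, so the Fubini--Study form of $\bP(W)$ descends to a semipositive form $\omega$ on $Y$ representing $\zeta$. Its kernel at each point is the line tangent to the factor $\tilde T$. In particular $\zeta$ is nef, and $a\zeta+f$ is ample for every $a>0$. We fix an integer $a\geq(n-2)\kappa N$, and embed $Y$ by a very ample line bundle of class $q(a\zeta+f)$. An irreducible subvariety $G\subset Y$ of codimension $2$ has degree
\[
\deg G=q^{n-2}a^{n-3}\left(a\,\zeta^{n-2}\cdot G+(n-2)\,\zeta^{n-3}\cdot f\cdot G\right),
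\]
where both intersection numbers are nonnegative integers. For $G=\Phi_u$ they are $0$ and $N$, so $\delta=q^{n-2}a^{n-3}(n-2)N$. If $\zeta^{n-2}\cdot G>0$, then $\deg G\geq\kappa\delta$ by the choice of $a$.

Assume that $\zeta^{n-2}\cdot G=0$. Then $\omega$ is degenerate on every tangent space of the smooth locus of $G$; being semipositive, its kernel is tangent to $G$. Hence the preimage of $G$ in $\tilde T\times\bP(W)$ contains the leaf $\tilde T\times\{[\tau]\}$ through each of its smooth points, and so it equals $\tilde T\times F$ for a closed subvariety $F\subset\bP(W)$ of pure codimension $2$. This subvariety is invariant under the monodromy group, which is Zariski dense in $\GL_r\times\GL_{r+1}$. The latter group is connected, so it preserves each component of $F$, and the irreducibility of $G$ implies that of $F$. Since $\zeta^{n-3}\cdot f\cdot G=\deg F$, we conclude by Proposition~\ref{classification}.
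\end{proof}

\subsection{Constructing the surface}
Fix real numbers $\varepsilon,\eta>0$ such that
\[
\varepsilon\kappa\leq1,\qquad\frac{\kappa}{1+\varepsilon}\geq\lambda,\qquad(1+\eta)^{n-2}\leq1+\varepsilon.
\]
Consider the points $(y,[w])\in\bP(A)$ such that $\mathrm{ev}_w:U\to B(y)$ is surjective, and $\varphi_u(y)$ has rank $r-1$ for a generator $u$ of its kernel. They form an open set, which is nonempty because a fiber of $\pi$ parametrizes all the nonzero elements of $W$ up to scalar. Let $Y^\circ\subset Y$ be its image, a dense open subset.

We choose, by descending induction on $j$, smooth irreducible varieties
\[
Y=X_n\supset X_{n-1}\supset\dots\supset X_2=S,
\]
where $X_j$ is cut out on $X_{j+1}$ by a general hypersurface of large degree $m_j$ in $\bP^M$. Write $\mu_j=m_j\cdots m_{n-1}$ and $\mu_n=1$. The requirements at each step are:

\begin{enumerate}[(a)]
\item Proposition~\ref{extension} applies to $X_j\subset X_{j+1}$, with the constants $C=2\kappa\delta\mu_{j+1}$ and $\eta$.
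\item $X_j$ meets $Y^\circ$, and $K_{X_j}$ is ample.
\item $\Phi_u\cap X_j$ has pure dimension $j-2$ for every $u\in\bP(U)$.
\end{enumerate}

Conditions (a) and (b) hold for $m_j\gg0$. As for (c), containing a given variety of positive dimension imposes at least $m_j+1$ conditions on forms of degree $m_j$. So if $m_j\geq\dim\bP(U)$, a general form does not vanish on any component of any $\Phi_u\cap X_{j+1}$.

By (b) and (c), Lemma~\ref{construction} applies to $U\subset\Hom(A|_S,B|_S)$. We obtain
\begin{equation}\label{upper}
\irr(S\times\bP^k)\leq d_0:=c_2(B-A)\cdot S=\mu_2\delta.
\end{equation}

\subsection{Excluding maps of low degree}
\begin{lem}\label{families}
Let $\cZ$ be a plane family of degree $d$ on $S$. Then:
\begin{enumerate}[{\rm (1)}]
\item $d\geq d_0/(1+\varepsilon)$.
\item If $d<\kappa d_0/(1+\varepsilon)$, then $\cZ$ is contained in a plane family $\cG$ on $Y$ whose general fiber is a union of $l$ distinct varieties $\Phi_u$, with $ld_0\leq(1+\varepsilon)d$.
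\end{enumerate}
\end{lem}
\begin{proof}
We may assume $d\leq\kappa d_0$. Starting from $\cZ_2=\cZ$, we construct plane families $\cZ_2\subset\dots\subset\cZ_n$ on $X_2,\dots,X_n$ such that
\[
\deg\cZ_j\leq(1+\eta)^{j-2}\,d\,\mu_j/\mu_2.
\]
Indeed, for $j<n$ the right-hand side is at most $2\kappa\delta\mu_{j+1}\cdot m_j$, so (a) produces $\cZ_{j+1}$ from $\cZ_j$. The last family $\cG=\cZ_n$ satisfies $\mu_2\deg\cG\leq(1+\varepsilon)d$. By Proposition~\ref{ambient} we have $\deg\cG\geq\delta$, which proves (1). In case (2) we have $\deg\cG<\kappa\delta$, and the same proposition shows that all components of the general fiber are of the form $\Phi_u$.
\end{proof}

In view of \eqref{upper}, the following completes the proof of Theorem~\ref{thmA}. The treatment of the residual cycle is adapted from the proof of \cite[Theorem~A]{LSU}.

\begin{prop}
The surface $S$ satisfies $\irr(S)\geq\kappa d_0/(1+\varepsilon)$.
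\end{prop}
\begin{proof}
Suppose that there is a dominant map $S\dashrightarrow\bP^2$ of degree $d<\kappa d_0/(1+\varepsilon)$. Let $\cZ$ be its graph, and take $\cG$ and $l$ as in Lemma~\ref{families}.(2). Let $\Sigma\subset\bP^2\times\bP(U)$ be the closure of the set of pairs $(b,u)$ with $b$ general and $\Phi_u\subset G_b$. All its components are surfaces dominating $\bP^2$, and its total degree over $\bP^2$ is $l$.

Let $\cW\subset S\times\bP(U)$ be the degeneracy scheme of the universal morphism
\[
A|_S\boxtimes\cO_{\bP(U)}(-1)\longrightarrow B|_S\boxtimes\cO_{\bP(U)}.
\]
It is finite over $\bP(U)$ by (c), so it has codimension $2$. Its class has degree $d_0$ on $S\times\{u\}$. On $\{x\}\times\bP(U)$ it restricts to the degree $2$ part of $(1-h)^{-r}$, which is $Nh^2$; here $h$ is the hyperplane class of $\bP(U)$.

Inside $S\times\bP^2\times\bP(U)$, the preimages of $\cW$ and $\Sigma$ meet properly, since their intersection is finite over $\Sigma$. Their product is thus an effective $2$-cycle supported on the whole intersection, and each of its components dominates $\bP^2$. Let $\cT$ be its pushforward to $S\times\bP^2$. From the class of $\cW$ we get
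\[
\deg(\cT/\bP^2)=ld_0,\qquad\deg(\cT/S)=N\cdot(h^2\cdot\Sigma).
\]
Since $\cZ\subset\cG$, the graph $\cZ$ is a component of $\cT$. The residual cycle $\cT-\cZ$ is effective, and its degree over $\bP^2$ is
\[
ld_0-d\leq\varepsilon d<\frac{\varepsilon\kappa d_0}{1+\varepsilon}\leq\frac{d_0}{1+\varepsilon}.
\]
By Lemma~\ref{families}.(1), none of its components dominates $S$. Therefore $\deg(\cT/S)=\deg(\cZ/S)=1$, which is not divisible by $N\geq3$. This is a contradiction.
\end{proof}

\begin{rem}
The bound \eqref{upper} is almost sharp. Given a map $S\times\bP^j\dashrightarrow\bP^{j+2}$ of degree $d$, the preimage of a general plane defines a plane family of degree $\leq d$ on $S$. Hence Lemma~\ref{families}.(1) gives $d_0/(1+\varepsilon)\leq\stabirr(S)\leq d_0$.
\end{rem}

\section{$K3$ surfaces}\label{sec:K3}

We turn to Theorem~\ref{thmC}. From now on, $(S,L)$ is a polarized $K3$ surface of genus $g$ with $\Pic(S)=\bZ\cdot L$.

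\subsection{Two stable bundles}
Given $r\geq1$, we perform the Euclidean divisions
\[
g=rs+e=(r+1)s'+e',\qquad0\leq e<r,\quad0\leq e'\leq r,
\]
and set $d:=s-s'+1\geq1$. By (F1) there are stable sheaves $A,B$ with
\[
v(A)=(r,-L,s),\qquad v(B)=(r+1,-L,s'),
\]
because these vectors have squares $2e-2$ and $2e'-2$. Both are locally free: otherwise, passing to the double dual would lower the square by at least twice the rank, against (F1). A direct computation gives
\begin{equation}\label{numerics}
c_2(B-A)=d,\qquad\chi(A,B)=d+1-e-e'.
\end{equation}
Let $V=\Hom(A,B)$. We have $\Ext^2(A,B)=\Hom(B,A)^\vee=0$ by stability, hence $\dim V\geq\chi(A,B)$. Note also that every nonzero subsheaf of $A$ or $B$ has $c_1=-cL$ with $c\geq1$.

\begin{lem}\label{finite}
For every nonzero $\varphi\in V$, the scheme $D(\varphi)$ is finite of length $d$.
\end{lem}
\begin{proof}
The image of $\varphi$ has rank $\rho\leq r$ and $c_1=-cL$ with $c\geq1$. As a quotient of $A$ it satisfies $c/\rho\leq1/r$, so $\rho=r$. The maximal minors of $\varphi$ then form a nonzero section of $\bigwedge^rB\otimes\det A^\vee\cong B^\vee$. This section cannot vanish on a curve, since $B^\vee$ is stable of slope $1/(r+1)<1$.
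\end{proof}

To apply Lemma~\ref{construction}, it remains to find a point satisfying its two conditions in the incidence variety
\[
Z:=\{(x,[w],[\varphi])\in\bP(A)\times\bP(V)\;|\;\varphi(w)=0\}.
\]
The fiber of $Z$ over $(x,[w])$ is $\bP(\ker\mathrm{ev}_w)$, and its fiber over $[\varphi]$ is the disjoint union of the spaces $\bP(\ker\varphi(x))$ for $x\in D(\varphi)$.

\subsection{Arbitrary genus}
Here we use the familiar device of proving a vanishing by applying (F1) to a stable extension (see for instance \cite[Section~2]{Mor}).

\begin{prop}\label{anygenus}
If $d\geq2(r+e+e')$, then $\irr(S\times\bP^{r-1})\leq d$.
\end{prop}
\begin{proof}
We claim that $\mathrm{ev}_w$ is surjective for every $x\in S$ and every nonzero $w\in A(x)$. If not, its image is annihilated by a surjection $B\to\bC_x$ onto a skyscraper sheaf; let $B'$ be the kernel. The map $\Hom(A,B)\to\Hom(A,\bC_x)$ is not surjective, so $\Ext^1(A,B')\neq0$. By Serre duality there is a nonsplit extension
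\[
0\longrightarrow A\longrightarrow G\longrightarrow B'\longrightarrow0.
\]

Let us check that the torsion free sheaf $G$, of slope $-2/(2r+1)$, is stable. For a sheaf $F$ with $c_1=-cL$, consider the additive function $\epsilon(F)=2\rk F-(2r+1)c$. As $2r+1$ is odd, a destabilizing subsheaf $F\subset G$ would have $\epsilon(F)\geq1$. Nonzero subsheaves of $A$ have $\epsilon\leq-1$. Subsheaves of $B'$ have $\epsilon\leq1$, with equality only if they have finite colength. Hence $F\cap A=0$, and $F$ maps isomorphically onto a subsheaf of finite colength in $B'$, over which the extension splits. But $\Ext^1(B'/F,A)=0$ since $A$ is locally free, so the extension itself splits. This contradiction proves that $G$ is stable.

Now $v(G)=v(A)+v(B)-(0,0,1)$, and \eqref{numerics} yields
\[
v(G)^2=(2e-2)+(2e'-2)-2\chi(A,B)+2(2r+1)=4(r+e+e')-2d-4\leq-4.
\]
This contradicts (F1), and the claim is proved.

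Since $\dim V\geq\chi(A,B)\geq2r+1\geq r+2$, the claim shows that $Z$ is a projective bundle over $\bP(A)$, with $\dim Z=\dim\bP(V)$. The projection $Z\to\bP(V)$ is surjective by Lemma~\ref{finite}, hence generically finite. So for general $\varphi$, the kernel of $\varphi(x)$ has dimension $1$ at every $x\in D(\varphi)$, and Lemma~\ref{construction} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}.(1)]
If $g\leq5$, a general net in $|L|$ gives $\irr(S)\leq8$. If $g\geq6$, let $r\geq1$ be the largest integer with $3r(r+1)(2r-1)\leq g$. The integer $d-1$ differs from $g/(r(r+1))$ by less than $1$, and
\[
6r-3\leq\frac{g}{r(r+1)}<\frac{3(r+2)(2r+1)}{r}\leq6r+21.
\]
Thus $6r-2\leq d<6r+23$. As $e+e'\leq2r-1$, Proposition~\ref{anygenus} gives $\stabirr(S)\leq d$. Finally $6r^3\leq g$, that is, $6r\leq(36g)^{1/3}$.
\end{proof}

\subsection{The spherical case}
When $r(r+1)$ divides $g$, both $A$ and $B$ are spherical and $\bP(V)$ has at least half the dimension of the Hilbert scheme $S^{[d]}$. Mumford's theorem then allows us to work with fewer morphisms.

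\begin{proof}[Proof of Theorem~\ref{thmC}.(2)]
We have $e=e'=0$, and the integer $d$ of the statement equals $s-s'+1$. Hence $\dim V\geq d+1\geq r+2$, and $Z\to\bP(A)$ is surjective. Its fibers are linear spaces, so there is a unique component $Z_0\subset Z$ dominating $\bP(A)$. If $\rho\leq r+1$ is the rank of $\mathrm{ev}_w$ at a general point of $\bP(A)$, then
\begin{equation}\label{dimZ}
\dim Z_0=\dim\bP(V)+(r+1-\rho)\geq d.
\end{equation}

The schemes $D(\varphi)$ have constant length, so they define a morphism $\bP(V)\to S^{[d]}$. It is not constant, because these schemes cover $S$; therefore it is finite. By the Hilbert--Burch theorem we have resolutions
\[
0\longrightarrow A\overset{\varphi}{\longrightarrow}B\longrightarrow\cO_S\longrightarrow\cO_{D(\varphi)}\longrightarrow0,
\]
which identify $\ker\varphi(x)$ with $\Tor_2(\cO_{D(\varphi)},\bC_x)$, that is, with the socle of $\cO_{D(\varphi),x}$.

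For $c\geq2$, let $P_c\subset\bP(V)$ be the locus where $\max_x\dim\ker\varphi(x)=c$. We stratify it according to the lengths $n_1,\dots,n_l$ of $D(\varphi)$ at the points of its support. The cycles of the schemes $D(\varphi)$ are all rationally equivalent, so by (F2) the supports along a stratum depend on at most $l$ parameters. For a fixed support, (F3) and Lemma~\ref{socle} show that $D(\varphi)$ depends on at most $\sum(n_i-1)-c=d-l-c$ parameters. Hence $\dim P_c\leq d-c$, and the preimage of $P_c$ in $Z$ has dimension at most $(d-c)+(c-1)=d-1$.

By \eqref{dimZ}, these preimages do not contain $Z_0$. So condition (1) of Lemma~\ref{construction} holds on a dense open subset of $Z_0$. This open subset is quasi-finite over $\bP(V)$, and then \eqref{dimZ} forces $\rho=r+1$. Thus condition (2) also holds at a general point of $Z_0$, and the proof is complete.
\end{proof}

\begin{rem}
For $r=2$ and $d=3$ we get $\irr(S\times\bP^1)\leq3$ in genus $12$. In this case the bundles $A,B$ and the resulting $\bP^3\subset S^{[3]}$ appear in \cite[Section~7]{MR}, where the points of this $\bP^3$ are imposed as base loci in order to prove $\irr(S)\leq4$.
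\end{rem}

\section{Further questions}\label{sec:questions}

In Theorem~\ref{thmA}, the ratio becomes large only when the number of added variables does. We do not know whether this is necessary:

\begin{QU}
Is $\irr(S)/\irr(S\times\bP^1)$ bounded among smooth projective surfaces?
\end{QU}

Let $S_g$ be a very general polarized $K3$ surface of genus $g$. If Stapleton's conjecture holds, then by Theorem~\ref{thmC} the ratio $\irr(S_g)/\stabirr(S_g)$ grows at least like $g^{1/6}$. The exponent $1/3$ is the limit of the construction in section~\ref{sec:K3}, since the inequality $\chi(A,B)\geq r+2$ requires $d>r$.

\begin{QU}
Is there a constant $c>0$ such that $\stabirr(S_g)\geq c\,g^{1/3}$ for all $g$?
\end{QU}

\begin{thebibliography}{BDELU17}

\bibitem[Ban24]{Ban} I.~Banerjee, \emph{Error terms for the motives of discriminant complements and a Cayley--Bacharach theorem}, arXiv:2403.07272.

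\bibitem[Bas12]{Bas12} F.~Bastianelli, \emph{On symmetric products of curves}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2493--2519.

\bibitem[Bas17]{Bas17} F.~Bastianelli, \emph{On irrationality of surfaces in $\bP^3$}, J. Algebra \textbf{488} (2017), 349--361.

\bibitem[BDELU17]{BDELU} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[BCSS85]{BCSS} A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. \textbf{121} (1985), 283--318.

\bibitem[Bri77]{Bri} J.~Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\bC\{x,y\}$}, Invent. Math. \textbf{41} (1977), 45--89.

\bibitem[BE16]{BE} M.~Bulois and L.~Evain, \emph{Nested punctual Hilbert schemes and commuting varieties of parabolic subalgebras}, J. Lie Theory \textbf{26} (2016), 497--533.

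\bibitem[CM25]{CM} N.~Chen and O.~Martin, \emph{A primer on measures of irrationality}, arXiv:2509.03783.

\bibitem[CC93]{CC} L.~Chiantini and C.~Ciliberto, \emph{A few remarks on the lifting problem}, Ast\'erisque \textbf{218} (1993), 95--109.

\bibitem[Ful98]{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GM86]{GM} M.~Green and I.~Morrison, \emph{The equations defining Chow varieties}, Duke Math. J. \textbf{53} (1986), 733--747.

\bibitem[GLP83]{GLP} L.~Gruson, R.~Lazarsfeld and C.~Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. \textbf{72} (1983), 491--506.

\bibitem[Huy16]{Huy} D.~Huybrechts, \emph{Lectures on $K3$ surfaces}, Cambridge University Press, 2016.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LSU23]{LSU} J.~Levinson, D.~Stapleton and B.~Ullery, \emph{Minimal degree fibrations in curves and the asymptotic degree of irrationality of divisors}, arXiv:2304.09963.

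\bibitem[MS05]{MS} E.~Miller and B.~Sturmfels, \emph{Combinatorial commutative algebra}, Springer, 2005.

\bibitem[Mor23]{Mor} F.~Moretti, \emph{The polarized degree of irrationality of $K3$ surfaces}, arXiv:2303.07289.

\bibitem[MR24]{MR} F.~Moretti and A.~Rojas, \emph{On the degree of irrationality of low genus $K3$ surfaces}, arXiv preprint, 2024.

\bibitem[Mum69]{Mum} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1969), 195--204.

\bibitem[Sta17]{Sta} D.~Stapleton, \emph{The degree of irrationality of very general hypersurfaces in some homogeneous spaces}, Ph.D. thesis, Stony Brook University, 2017.

\bibitem[Yan18]{Yang} R.~Yang, \emph{On irrationality of hypersurfaces in $\bP^{n+1}$}, arXiv:1803.07704.

\end{thebibliography}

\end{document}
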